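\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
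\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cond}{cond}

\begin{document}

\title{Values of invariants on lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative Oppenheim theorem for general linear actions of semisimple groups. Let $H<\SL(V)$ be semisimple without compact factors, and suppose that the positive eigenvalues of each $\R$-diagonalizable $Y\in\fh$ have no larger sum on $V$ than on $\fh$. We show that, for every algebraic lattice with dense $H$-orbit, the lattice points in the regions swept out by $H$ are counted by volume, outside an explicit family of rational subspaces. If $V$ is irreducible and the inequality is strict, algebraicity is not needed and nothing is removed.

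This contains the theorem of Eskin--Margulis--Mozes for signature $(p,q)$ with $p\ge3$. For algebraic lattices it contains the main terms in signatures $(2,2)$ and $(2,1)$ and in the Kim--Oh theorem on determinants. Among the new cases are Gram matrices of tuples of integer vectors under an irrational quadratic form, determinants of symmetric matrices, and characteristic polynomials.
\end{abstract}

\maketitle

\section{Introduction}

The integer points at which an irrational indefinite quadratic form takes a value in a given interval are, with known exceptions, counted by a volume \cite{DM93,EMM98,EMM05,Kim}. Kim and Oh \cite{KO} recently proved the same for the determinant on lattices in $\M_n(\R)$. In each case the polynomial is an invariant of a semisimple group, and the lower bound comes from Ratner's theorems. The upper bound needs a sharp estimate in the cusp of the space of lattices. So far that estimate has been found one representation at a time.

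In this paper we prove it for every representation that satisfies one inequality between weights and roots, and we deduce a counting theorem in the same generality.

Let $V$ be a real vector space of dimension $N$. Let $H<\SL(V)$ be a nontrivial connected semisimple Lie group without compact factors, with Lie algebra $\fh$. Fix a Euclidean structure on $V$ for which $H$ is closed under transposition. Put $K=H\cap\SO(V)$, and let $\fp$ be the space of symmetric elements of $\fh$. For $Y\in\fp$, let $\rho_V(Y)$ and $\rho_\fh(Y)$ be the sums of the positive eigenvalues of $Y$ and of $\ad Y$, with multiplicity; this notation is from \cite{BK}. Our hypothesis is
\begin{equation}\label{W}
\rho_V(Y)\le\rho_\fh(Y)\qquad\text{for all }Y\in\fp .
\end{equation}
We call \eqref{W} \emph{strict} if equality holds only at $Y=0$. On a Weyl chamber $\rho_V$ is convex and $\rho_\fh$ is linear, so only the edges of the chamber need to be tested.

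For a $\Q$-split group, the strict inequality is Weil's criterion for the convergence of the theta integral in the Siegel--Weil formula \cite{Weil,Igusa}. Thus \eqref{W} is Weil's range together with its boundary.

\subsection{The counting theorem}
Write $V^{Y>0}$ and $V^{Y\ge0}$ for the sums of the eigenspaces of $Y$ with positive and with nonnegative eigenvalue.

\begin{definition}
A subspace $0\ne W\ne V$ is \emph{critical} if it is $H$-invariant, or if
$$V^{Y>0}\subset W\subset V^{Y\ge0}$$
for some nonzero $Y\in\fp$ with $\rho_V(Y)=\rho_\fh(Y)$.
\end{definition}

Let $\Lambda<V$ be a lattice. A subspace is \emph{rational} if it is spanned by vectors of $\Lambda$. We call $\Lambda$ \emph{algebraic} if, in a basis of $\Lambda$, the Lie algebra $\fh$ is spanned by matrices with algebraic entries.

Let $H^{(1)},\dots,H^{(\nu)}$ be the simple factors of $H$. Write $h=h^{(1)}\cdots h^{(\nu)}$; the components are unique up to the center, which lies in $K$. Using the operator norm, set
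$$\langle h\rangle=\max_j\|h^{(j)}\|,\qquad H_T=\{h\in H:\langle h\rangle\le T\}.$$
Fix a ball $B\subset V$ centered at $0$. We count lattice points in the region $H_TB$ swept out by $B$. A family of sets has \emph{bounded complexity} if, for some $d$, each member is a Boolean combination of at most $d$ sets $\{P>0\}$ with $P$ a polynomial of degree at most $d$.

\begin{theorem}\label{main}
Suppose that $H\Lambda$ is dense in the space of lattices with the covolume of $\Lambda$, and that one of the following holds:
\begin{enumerate}
\item \eqref{W} holds and $\Lambda$ is algebraic;
\item \eqref{W} is strict and $V$ is irreducible.
\end{enumerate}
Let $R_T\subset H_TB$ be sets of bounded complexity such that no point of $\Lambda\cap R_T$ lies in a rational critical subspace. Then
\begin{equation}\label{asymp}
\#(\Lambda\cap R_T)=\frac{\vol(R_T)}{\covol(\Lambda)}+o\bigl(\vol(H_TB)\bigr)\qquad(T\to\infty).
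\end{equation}
\end{theorem}

In case (2) there are no critical subspaces. To study an $H$-invariant polynomial map $F$, one takes for $R_T$ the part of $H_TB$ on which $F$ lies in a given box. There is no restriction on the degrees or on the number of the components of $F$.

Theorem \ref{general} below is more general. It allows Diophantine lattices and some smaller orbit closures.

\subsection{Three applications}
The first is an irrational counterpart of Siegel's theorem on the representation of one quadratic form by another.

\begin{theorem}\label{gram}
Let $Q$ be a quadratic form of signature $(p,q)$ in $m=p+q$ variables, with $p\ge\max(q,3)$ and $q\ge1$, that is not proportional to a rational form. Suppose that
\begin{itemize}
\item $1\le \ell\le p-2$; or
\item $\ell=p-1$, $q\ge2$, and $Q$ has algebraic coefficients.
\end{itemize}
Let $\Omega$ be a nonempty bounded open semialgebraic set of nonsingular symmetric $\ell\times\ell$ matrices with at most $q$ negative eigenvalues, and put
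$$R_T=\{(v_1,\dots,v_\ell)\in(\R^m)^\ell:\ \|v_i\|<T,\ (Q(v_i,v_j))_{i,j}\in\Omega\}.$$
Then, with $r=\min(\ell,q)$,
$$\#\bigl((\Z^m)^\ell\cap R_T\bigr)\sim\vol(R_T)\asymp T^{r(m-r-1)}.$$
\end{theorem}

For $\ell=1$, the condition $\ell\le p-2$ is the condition $p\ge3$ of \cite{EMM98}.

The symmetric determinant is to signature $(2,1)$ what the full determinant is to signature $(2,2)$.

\begin{theorem}\label{sym}
Let $n\ge3$, and let $\Lambda<\Sym_n(\R)$ be a lattice of symmetric matrices with algebraic entries such that $\det(\Lambda)$ lies in no scalar multiple of $\Z$. For every norm on $\Sym_n(\R)$ and all $a<b$,
$$\#\{v\in\Lambda:\|v\|<T,\ a<\det v<b,\ \det v\neq0\}\sim\frac{C(b-a)}{\covol(\Lambda)}\,T^{n(n-1)/2},$$
where $C>0$ depends only on the norm.
\end{theorem}

The third application concerns all the eigenvalues of a matrix at once. For $v\in\M_n(\R)$, let $\chi_v\in\R^n$ list the non-leading coefficients of its characteristic polynomial. Put $\cond(h)=\|h\|\|h^{-1}\|$. We order matrices by their eigenvector condition number
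$$\varkappa(v)=\inf\{\cond(h):h\in\SL_n(\R),\ h^{-1}vh\text{ is normal}\}.$$

\begin{theorem}\label{eig}
Let $n\ge2$, and let $\Lambda<\M_n(\R)$ be a lattice with algebraic entries whose orbit under conjugation by $\SL_n(\R)$ is dense. Suppose that the form $\tr(vw)$ is nondegenerate on every rational subspace. Let $\Omega\subset\R^n$ be a nonempty bounded open box, and put $R_T=\{v:\varkappa(v)<T,\ \chi_v\in\Omega\}$. Then
$$\#(\Lambda\cap R_T)\sim\frac{\vol(R_T)}{\covol(\Lambda)}\asymp
\begin{cases}T^{n^2/4}&\text{if $n$ is even},\\ T^{(n^2-1)/4}\log T&\text{if $n$ is odd}.\end{cases}$$
\end{theorem}

Explicit lattices with these properties are given in \S\ref{s:eig}. Other representations satisfying \eqref{W} include $\wedge^3\R^6$ and the representations of dimensions $27$ and $56$ of the split groups $E_6$ and $E_7$. Their invariants have degrees $4$, $3$ and $4$.

\subsection{The moment bound}
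Let $\Lambda^\circ$ be the set of nonzero points of $\Lambda$ that lie in no rational critical subspace. For $h=ke^Y$ with $k\in K$ and $Y\in\fp$, put $|h|=|Y|=(\tr Y^2)^{1/2}$. Call $g\in H$ \emph{$\theta$-balanced} if $|g^{(j)}|\ge\theta|g|$ for all $j$. If $H$ is simple, every element is $1$-balanced.

Diophantine lattices are defined in Definition \ref{dioph}. They include all the lattices in (1) and (2) above.

\begin{theorem}\label{moment}
Assume \eqref{W}, let $\Lambda$ be Diophantine, and let $\theta>0$. There is $c>0$ such that, for every $R>0$,
$$\sup_{g\ \theta\text{-balanced}}\ \int_K\#\{v\in\Lambda^\circ:\|gkv\|\le R\}^{1+c}\,dk<\infty .$$
\end{theorem}

No assumption is made here on the closure of $H\Lambda$. Remark \ref{sharp} explains why \eqref{W} and the removal of critical subspaces are the natural hypotheses.

\subsection{Relation to earlier work}
For $\SO(p,q)$ acting on $\R^{p+q}$, with $p\ge q$, condition \eqref{W} is strict exactly when $p\ge3$. This is the case of Eskin--Margulis--Mozes \cite{EMM98}. Equality occurs in signature $(2,2)$ \cite{EMM05}, in signature $(2,1)$ \cite{Kim}, and for the determinant \cite{KO}. In these three cases the critical subspaces are the isotropic and degenerate subspaces removed in those papers, and Theorem \ref{main} recovers their main terms for algebraic lattices. Our Diophantine condition differs from theirs. Unlike those papers, we do not count the points inside critical subspaces.

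Density of Gram matrices goes back to Dani--Margulis \cite{DM89} and Borel--Prasad \cite{BP}. Gorodnik--Weiss \cite{GW} counted Gram matrices of unimodular integer frames, Han \cite{Han} studied tuples under symplectic forms, and Han--Lim--Mallahi-Karai \cite{HLM} counted joint values of a quadratic and a linear form. Yukie \cite{Yukie} proved density results for forms arising from prehomogeneous vector spaces. Integer matrices with a fixed characteristic polynomial were counted by Eskin--Mozes--Shah \cite{EMS}.

Two limitations should be stated. First, we obtain no rate of convergence; see \cite{Lin} for recent effective equidistribution theorems. Second, \eqref{asymp} is an asymptotic formula only when $R_T$ fills a positive proportion of $H_TB$. This holds for norm balls in Theorems \ref{gram} and \ref{sym}, but we do not obtain a norm-ball version of Theorem \ref{eig}.

\subsection{Main ideas}
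As in \cite{EMM98}, the count is reduced to averages of Siegel transforms over translates $gK\Lambda$. From \cite{Kim,KO} we take the plan of combining contraction away from an exceptional set with an avoidance estimate for that set. Three steps are new.

\begin{enumerate}
\item \emph{Local estimates from convexity.} The function $h\mapsto\log\|hw\|$ is convex on $K\backslash H$. We show that, after regularization, any convex Lipschitz function is close to a Busemann function on large balls. The integrals we need are then bounded by Jacobians on flag varieties. This replaces the sublevel estimates of \cite{KO}, which use Schur modules and complex singularity exponents. A different comparison of $\log\|hw\|$ with Busemann functions appears in \cite{ST}.

\item \emph{Induction on pairs of heights.} We follow a short subspace back to the last time it was not isolated by a gap in the successive minima. At that time its height is the geometric mean of the two neighboring heights. This gives an induction on the functions $\sqrt{\alpha_i\alpha_j}$. It needs neither auxiliary heights nor the inequality of Benoist--Quint \cite{BQ} used in \cite{KO}.

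\item \emph{An efficient covering.} We cover $H_TB$ by $O(\vol(H_TB))$ ellipsoids of bounded volume, selected by a convex minimization problem. This replaces the explicit fiber integrals of earlier work and uses no knowledge of the orbits of $H$.
\end{enumerate}

\subsection*{Organization of the paper}
Section \ref{s:prelim} collects facts on $K$-averages. Sections \ref{s:convex} and \ref{s:local} prove the local estimates, and Section \ref{s:moment} proves Theorem \ref{moment}. Section \ref{s:cover} constructs the covering, and Section \ref{s:count} proves Theorem \ref{main}. Section \ref{s:ex} treats the three applications.

\section{Averages over the maximal compact subgroup}\label{s:prelim}

This section fixes notation and records three standard estimates. Let $\fa\subset\fp$ be maximal abelian, let $\fa^+$ be a closed Weyl chamber, and put $A=\exp\fa$ and $A^+=\exp\fa^+$. Let $U$ be the unipotent group of the positive roots, and let $P^-$ be the opposite minimal parabolic subgroup.

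Every representation of $H$ carries an inner product for which $K$ is orthogonal and $\fp$ is symmetric. The measure $dk$ has mass one. Implied constants may depend on $H$, $V$, $\Lambda$ and on parameters fixed in the statement.

The functions $k\mapsto\|Gkw\|^2$, for $w$ in a given representation and $G$ any linear map, lie in a finite-dimensional space of analytic functions on the connected group $K$. By \cite[Proposition 3.4]{KM}, they are uniformly $(C,\tau)$-good near each point of $K$. This means that on every small coordinate ball, the set where such a function is less than $\e$ times its supremum has relative measure at most $C\e^\tau$. Moreover, their suprema over a fixed ball and over $K$ are comparable.

\begin{lemma}\label{sup}
Let $E$ be a representation of $H$, let $g\in H$, and let $0\ne w\in E$.
\begin{enumerate}
\item For all small $s>0$, one has $\int_K\|gkw\|^{-s}dk\ll(\sup_k\|gkw\|)^{-s}$.
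\item One has $\sup_k\|gkw\|\gg\|w\|$. If $E$ is irreducible and $H^{(j)}$ acts nontrivially, then $\sup_k\|gkw\|\gg e^{c|g^{(j)}|}\|w\|$ for some $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from goodness. For (2), we may assume that $E$ is irreducible and $g=e^X$ with $X\in\fa^+$. Let $\pi$ be the projection onto the highest weight space $E_\lambda$. Since $KE_\lambda=HE_\lambda$ spans $E$, the expression $\sup_k\|\pi(kw)\|$ is a norm in $w$. Hence $\sup_k\|gkw\|\gg e^{\lambda(X)}\|w\|$. The weight $\lambda$ is dominant, and it is nonzero on each factor that acts nontrivially.
\end{proof}

The next lemma is the selected-vector nondivergence theorem of Kim--Oh \cite[Proposition 7.3]{KO}, applied on finitely many coordinate balls. It is a form of the results of Kleinbock--Margulis \cite{KM} and Kleinbock \cite{Kl}.

\begin{lemma}\label{KM}
For each representation $E$ there is $\tau>0$ with the following property. Let $\Upsilon$ be a set of primitive vectors of a lattice in $E$, let $G\in\GL(E)$, and let $0<\varrho\le1$. Suppose that
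$$\sup_k\|Gk(x_1\wedge\dots\wedge x_m)\|\ge\varrho^m$$
for all linearly independent $x_1,\dots,x_m\in\Upsilon$. Then the set of $k$ such that $\|Gkx\|\le\e$ for some $x\in\Upsilon$ has measure $\ll_E(\e/\varrho)^\tau$.
\end{lemma}

Finally, we split one average into two, much as in \cite[Section 5]{EMM98}.

\begin{lemma}\label{split}
There is a compact set $\cC\subset H$ with the following property. Let $f_1,f_2,\tilde f_1,\tilde f_2$ be nonnegative Borel functions on $H$ with $f_i(h)\le\tilde f_i(qh)$ for all $q\in\cC$ and $h\in H$. Then, for $a,b\in A^+$,
$$\int_Kf_1(ak)f_2(bak)\,dk\ll\int_K\tilde f_1(ak)\int_K\tilde f_2(bk'ak)\,dk'\,dk ,$$
with a constant depending only on $H$.
\end{lemma}

\begin{proof}
For $k'$ in a small neighborhood $\mathcal O$ of $e$, write $k'=pu$ with $p\in P^-$ and $u\in U$ bounded. Then $a^{-1}ua$ is bounded, so it equals $p'k''$ with $p'\in P^-$ bounded and $k''\in K$. Thus $k'a=qak''$, where $q=pap'a^{-1}\in P^-$ is bounded. Hence
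$$ak=(k'^{-1}q)\,ak''k,\qquad bk'ak=(bqb^{-1})\,bak''k,$$
and both elements in parentheses lie in a fixed compact set $\cC$. The integrand on the right is therefore at least $f_1(ak''k)f_2(bak''k)$. Integrate over $k\in K$, and then over $k'\in\mathcal O$.
\end{proof}

\section{Convex functions on the symmetric space}\label{s:convex}

The aim of this section is an integral inequality that does not involve $V$. Let $S=K\backslash H$, with base point $o=K$ and distance $d(x,y)=|xy^{-1}|$. It is a Hadamard manifold whose geodesics are $s\mapsto Ke^{sY}h$, $Y\in\fp$. We identify functions on $S$ with left $K$-invariant functions on $H$.

For $h=ke^Y$, put $D(h)=\rho_\fh(Y)$. This is the logarithm of the norm of $h$ on the exterior algebra of $\fh$. So $D$ is subadditive, and $D(h^{-1})=D(h)\le C_0|h|$.

In any representation, the functions $\log\|xw\|$, $\log\|x\|$ and $\log\|x^{-1}\|$ are convex on $S$, and $\log\|xy^{-1}\|$ is convex on $S\times S$. This follows from the three-lines theorem, because $e^{isY}$ is unitary.

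\begin{theorem}\label{convex}
Let $\psi:S\to\R$ be convex, with $|\psi(x)-\psi(y)|\le D(xy^{-1})$ for all $x,y$. Then, for every $\e>0$,
$$\int_Ke^{-\psi(gk)}\,dk\ll_\e e^{\e|g|}e^{-\psi(o)}\qquad(g\in H),$$
with a constant independent of $\psi$.
\end{theorem}

\subsection{Busemann functions}
For $\mu\in\fa^+$, define $\beta_\mu(h)=\langle\mu,X\rangle$ when $h\in Ke^XU$ with $X\in\fa$. The vertices of the polytope in the next proof are known; compare \cite{CKM}.

\begin{lemma}\label{bus}
If $\langle\mu,Y\rangle\le\rho_\fh(Y)$ for all $Y\in\fa^+$, then $\int_Ke^{-\beta_\mu(gk)}dk\le1$ for all $g\in H$.
\end{lemma}

\begin{proof}
Identify $\fa$ with its dual. Let $\sigma$ be the sum of the positive roots with multiplicity, so that $\rho_\fh=\langle\sigma,\cdot\rangle$ on $\fa^+$. Write $\sigma-\mu=\sum c_\alpha\alpha$ over the simple roots. The admissible $\mu$ form the polytope given by $c_\alpha\ge0$ and $\langle\mu,\alpha\rangle\ge0$ for all simple $\alpha$. It is compact, since $|\mu|^2\le\langle\sigma,\mu\rangle$. The integral is convex in $\mu$, so we may assume that $\mu$ is a vertex.

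If $c_\alpha=0$, then $\langle\mu,\alpha\rangle\ge\langle\sigma,\alpha\rangle>0$. So at a vertex exactly one of the two inequalities is an equality for each $\alpha$. Hence $\mu$ is the projection of $\sigma$ onto $J^\perp$ for a set $J$ of simple roots. This projection is the sum of the roots in the unipotent radical of the parabolic subgroup $P_J$. Then $k\mapsto e^{-\beta_\mu(gk)}$ is the Jacobian of $g$ on $H/P_J$, and its integral is $1$.
\end{proof}

\subsection{Regularization}
For $t>0$, consider the Moreau--Yosida envelope
$$\psi_t(x)=\min_{y\in S}\Bigl(\psi(y)+\frac{d(x,y)^2}{2t}\Bigr).$$
The minimum is attained at a unique point $J(x)$, and the map $J$ is $1$-Lipschitz \cite{Jost}, \cite[Section 2.2]{Bacak}. Testing the minimum at $x$ with $J(x')$, and at $x'$ with $J(x)$, shows that $\psi_t$ is $C^1$ and
$$\nabla\psi_t(x)=-t^{-1}\exp_x^{-1}J(x).$$
Since $\psi$ is $C_0$-Lipschitz, so is $\psi_t$, and $\psi-C_0^2t\le\psi_t\le\psi$.

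\begin{lemma}\label{onestep}
For $b,h\in H$, one has $\int_Ke^{-\psi_t(bkh)}dk\le e^{|b|^2/t}e^{-\psi_t(h)}$.
\end{lemma}

\begin{proof}
The hypotheses on $\psi$ are invariant under right translation. So we may assume that $h=e$ and that $\mu=\nabla\psi_t(o)$ lies in $\fa^+$. Then $J(o)=Ke^{-t\mu}$.

Let $Y\in\fp$ and $y_s=Ke^{sY}e^{-t\mu}$. As $s\downarrow0$, minimality of $y_0=J(o)$ gives
$$s\rho_\fh(Y)\ge\psi(y_s)-\psi(y_0)\ge\frac{d(o,y_0)^2-d(o,y_s)^2}{2t}=s\langle\mu,Y\rangle+o(s).$$
Thus Lemma \ref{bus} applies to $\mu$.

We now compare $\psi_t$ with $\beta_\mu$. Let $x=Kp$ with $p\in AU$. Since $\beta_\mu(hp)=\beta_\mu(h)+\beta_\mu(p)$, the geodesic $c(s)=Ke^{-s\mu}p$ leaves $x$ with velocity $-\nabla\beta_\mu(x)$. Its distance to $Ke^{-s\mu}$ is $|e^{-s\mu}pe^{s\mu}|$. This is convex and bounded for $s\ge0$, hence nonincreasing. Therefore
$$d(c(t),J(x))\le d(c(t),J(o))+d(J(o),J(x))\le2d(o,x).$$
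The map $\exp_x^{-1}$ is $1$-Lipschitz, so $|\nabla\beta_\mu(x)-\nabla\psi_t(x)|\le2d(o,x)/t$. Integration from $o$ gives
$$|\psi_t(x)-\psi_t(o)-\beta_\mu(x)|\le d(o,x)^2/t.$$
Take $x=Kbk$ and apply Lemma \ref{bus}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
We may assume that $g\in A^+$. Given $r\ge1$, write $g=b^n$ with $b\in A^+$ and $n=\lceil|g|/r\rceil$, and take $t=r^2$. Put $I_l=\int_Ke^{-\psi_t(b^lk)}dk$. Since $\psi_t$ is $C_0$-Lipschitz, Lemmas \ref{split} and \ref{onestep} give $I_{l+1}\le CI_l$, where $C$ depends only on $H$. Hence
$$\int_Ke^{-\psi(gk)}dk\le I_n\le C^{1+|g|/r}e^{C_0^2r^2}e^{-\psi(o)}.$$
Choose $r$ with $C^{1/r}\le e^\e$.
\end{proof}

\section{Critical subspaces and local contraction}\label{s:local}

In this section we apply Theorem \ref{convex} to exterior powers, and we define Diophantine lattices. Until the end of Section \ref{s:count} we assume \eqref{W}.

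\subsection{The critical cones}
For $1\le i\le N-1$, let $\cZ_i^0$ be the space of $H$-fixed vectors in $\wedge^iV$, and put
$$\cZ_i=\cZ_i^0\cup\{w\in\wedge^iV:\ Yw=\rho_\fh(Y)w\text{ for some }0\ne Y\in\fp\}.$$
The largest eigenvalue of $Y$ on the exterior algebra of $V$ is $\rho_V(Y)$. A Pl\"ucker vector of $W$ has this eigenvalue exactly when $V^{Y>0}\subset W\subset V^{Y\ge0}$. So $W$ is critical if and only if its Pl\"ucker vectors lie in $\cZ_i$, where $i=\dim W$. It is invariant if and only if they lie in $\cZ_i^0$.

Let $Y_1,Y_2,\dots$ generate the edges of $\fa^+$, and put
$$E_{ij}=\{w\in\wedge^iV:Y_jw=\rho_\fh(Y_j)w\}.$$

\begin{lemma}\label{cone}
One has $\cZ_i=\cZ_i^0\cup\bigcup_jKE_{ij}$. This is an $H$-invariant real algebraic cone.
\end{lemma}

\begin{proof}
The operators $\rho_\fh(Y_j)-Y_j$ are positive semidefinite on $\wedge^iV$, and $\rho_\fh$ is linear on $\fa^+$. So if $Y=\sum y_jY_j\in\fa^+$ and $Yw=\rho_\fh(Y)w$, then $w\in E_{ij}$ whenever $y_j>0$. This proves the formula.

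The space $E_{ij}$ is either zero or the top eigenspace of $Y_j$. It is therefore stable under a parabolic subgroup, and $KE_{ij}=HE_{ij}$. For the same reason $H_\C(E_{ij}\otimes\C)$ is Zariski closed and is swept out by the compact form of $H_\C$. It remains to show that each real point $w\ne0$ of this variety lies in $\cZ_i$.

We have $Y'w=\rho_\fh(Y_j)w$ for a Hermitian conjugate $Y'\in\fh_\C$ of $Y_j$. Its real part $Y=(Y'+\overline{Y'})/2$ lies in $\fp$ and satisfies $Yw=\rho_\fh(Y_j)w$. In particular $Y\ne0$ and $\rho_\fh(Y_j)\le\rho_\fh(Y)$. The reverse inequality holds because the sum of the positive eigenvalues is a convex function of a Hermitian operator. Thus $w\in\cZ_i$.
\end{proof}

\subsection{Local contraction}
For a unit vector $w\in\wedge^iV$, put $\delta_s(w)=\dist(w,\cZ_i^0)$ if $0<s<1$, and $\delta_1(w)=\dist(w,\cZ_i)$.

\begin{proposition}\label{local}
Let $w\in\wedge^iV$ be a unit vector.
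\begin{enumerate}
\item For all $\e>0$ and $g\in H$, one has $\int_K\|gkw\|^{-1}dk\ll_\e e^{\e|g|}$.
\item For $0<s\le1$ and $\theta>0$ there is $\kappa>0$ such that, for $\theta$-balanced $g$,
$$\int_K\|gkw\|^{-s}dk\ll\bigl(\delta_s(w)e^{\kappa|g|}\bigr)^{-s}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{W}, the function $\log\|xw\|$ satisfies the hypotheses of Theorem \ref{convex}. This gives (1).

We next claim that, for some $p>1$,
\begin{equation}\label{slow}
\|hw\|\ge\delta_1(w)e^{-D(h)/p}\qquad(h\in H).
\end{equation}
Write $h=k'e^{-Y}k$ with $Y=\sum y_jY_j\in\fa^+$, and let $y_j$ be the largest coefficient. The component of $kw$ in $E_{ij}^\perp$ has norm at least $\delta_1(w)$. On this $\fa$-invariant subspace $Y_j\le\rho_\fh(Y_j)-c$ for some $c>0$, so $Y\le D(h)-cy_j$ there. Since $y_j\gg D(h)$, the claim follows.

Suppose that $\delta_1(w)>0$, and set
$$\psi(x)=\inf_{y\in S}\bigl(p\log\|yw\|+D(xy^{-1})\bigr).$$
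Then $\psi(x)\le p\log\|xw\|$, and $\psi(o)\ge p\log\delta_1(w)$ by \eqref{slow}. The function $\psi$ is convex, as a partial infimum of a jointly convex function. It satisfies the Lipschitz hypothesis of Theorem \ref{convex} because $D$ is subadditive.

Put $f(k)=\|gkw\|^{-1}$. Lemma \ref{sup}, part (1), and Theorem \ref{convex} for this $\psi$ give, in turn,
$$\|f\|_{L^{s_0}}\ll\frac{e^{-c|g|}}{\dist(w,\cZ_i^0)},\qquad\|f\|_{L^1}\ll_\e e^{\e|g|},\qquad\|f\|_{L^p}\ll_\e\frac{e^{\e|g|}}{\delta_1(w)} .$$
Here $s_0<s$ is small and $g$ is $\theta$-balanced. If $s<1$, interpolate between the first two bounds by H\"older's inequality. If $s=1$, interpolate between the first and the third. Taking $\e$ small gives (2).
\end{proof}

\subsection{Diophantine lattices}
For $\cZ\in\{\cZ_i^0,\cZ_i\}$ and $d\ge1$, let $\cM_d(\cZ)\subset(\wedge^iV)^{\otimes d}$ be the span of the tensors $w^{\otimes d}$ with $w\in\cZ$ decomposable.

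\begin{definition}\label{dioph}
A lattice $\Lambda$ is \emph{Diophantine} if, for each such space $\cM=\cM_d(\cZ)$, there is $\xi>0$ with
$$\dist(x,\cM)\gg\|x\|^{-\xi}\qquad\text{for all }x\in(\wedge^i\Lambda)^{\otimes d}\smallsetminus\cM .$$
\end{definition}

\begin{lemma}\label{liou}
Suppose that, in a basis of $\Lambda$, the invariant subspaces and the critical subspaces form semialgebraic families defined over the real algebraic numbers. Then $\Lambda$ is Diophantine. This holds if $\Lambda$ is algebraic, or if $V$ is irreducible and \eqref{W} is strict.
\end{lemma}

\begin{proof}
By the Tarski--Seidenberg principle \cite{BCR}, each $\cM$ is cut out by linear forms with algebraic coefficients. Liouville's inequality for these forms gives the required bound.

By Lemma \ref{cone}, one may let $Y$ range over all $\R$-diagonalizable elements of $\fh$ in the definition of $\cZ_i$. So both families are defined by first-order formulas in $\fh$ alone, which settles the algebraic case. In the last case both families are empty.
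\end{proof}

\section{Avoidance and uniform moment bounds}\label{s:moment}

We now prove Theorem \ref{moment}. For a rational subspace $W$, let $\mathsf w_W$ be the wedge product of a basis of $\Lambda\cap W$.

\subsection{Avoiding almost critical subspaces}
The rescaling in the next proof is adapted from \cite[Section 7]{KO}.

\begin{proposition}\label{avoid}
Let $\Lambda$ be Diophantine, let $\cZ\in\{\cZ_i^0,\cZ_i\}$, and let $C\ge1$. There is $c>0$ with the following property. For $g\in H$ and $0<\eta<1$, consider the $k\in K$ for which some $i$-dimensional rational $W$ satisfies
$$\mathsf w_W\notin\cZ,\qquad\|gk\mathsf w_W\|\le C,\qquad\dist(gk\mathsf w_W,\cZ)\le\eta\|gk\mathsf w_W\|.$$
These $k$ form a set of measure $\ll\eta^c$.
\end{proposition}

\begin{proof}
By Lemma \ref{cone}, $\cZ$ is the zero set of a family of forms of some degree $d$. Put $E=(\wedge^iV)^{\otimes d}$, $\Delta=(\wedge^i\Lambda)^{\otimes d}$ and $\cM=\cM_d(\cZ)$. A decomposable $w$ lies in $\cZ$ if and only if $w^{\otimes d}\in\cM$. The {\L}ojasiewicz inequality \cite{BCR}, on the set of unit decomposable vectors, gives $\dist(w^{\otimes d},\cM)\ll\dist(w,\cZ)^{c_1}$.

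Put $\zeta=\eta^{c_1}$, and let $\Upsilon$ be the set of primitive vectors of $\Delta$ outside $\cM$. For each $k$ in the statement there is $x\in\Upsilon$ with $\|gkx\|\ll1$ and $\dist(gkx,\cM)\ll\zeta$. Let $\Theta$ act as the scalar $\e$ on $\cM$ and as $\e/\zeta$ on $\cM^\perp$, where
$$\e=\zeta^{1/((\xi+1)\dim E)}.$$
Then $\Theta$ commutes with $H$, and $\|\Theta gkx\|\ll\e$.

By Lemma \ref{KM}, it suffices to show that $\sup_k\|gk\Theta\omega\|\gg1$ for every nonzero $\omega=x_1\wedge\dots\wedge x_m$ with $x_j\in\Upsilon$. By Minkowski's second theorem, the span of the $x_j$ is spanned by vectors of $\Delta$ of norm $\ll\|\omega\|$. One of them, say $x$, lies outside $\cM$. Therefore
$$\dist(\omega,\wedge^m\cM)\ge\|\omega\|\,\frac{\dist(x,\cM)}{\|x\|}\gg\|\omega\|^{-\xi}.$$
By Lemma \ref{sup}(2),
$$\sup_k\|gk\Theta\omega\|\gg\|\Theta\omega\|\gg\e^m\max\bigl(\|\omega\|,\zeta^{-1}\|\omega\|^{-\xi}\bigr)\ge\e^m\zeta^{-1/(\xi+1)}\ge1 .$$
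This proves the proposition.
\end{proof}

\subsection{Height functions}
Let $\lambda_1(h)\le\dots\le\lambda_N(h)$ be the successive minima of $h\Lambda$. Put
$$\alpha_i=(\lambda_1\cdots\lambda_i)^{-1},\qquad\alpha=\max_{0\le i\le N}\alpha_i,\qquad\gamma_i=\lambda_{i+1}/\lambda_i .$$
Choose, measurably in $Kh$, a flag of rational subspaces $W_0(h)\subset\dots\subset W_N(h)$ such that $hW_i(h)$ is spanned by vectors realizing the first $i$ minima. Minkowski's second theorem gives $\alpha_N\asymp1$, $\alpha_i\gg1$, and $\alpha_i(h)\asymp\|h\mathsf w_{W_i(h)}\|^{-1}$. Directly from the definitions,
\begin{equation}\label{gm}
\alpha_i^2=\gamma_i\,\alpha_{i-1}\alpha_{i+1},
\end{equation}
and, for $q\in H$,
\begin{equation}\label{stable}
\gamma_i(qh)\le\cond(q)\gamma_i(h),\qquad W_i(qh)=W_i(h)\ \text{ if }\gamma_i(h)>\cond(q).
\end{equation}

\begin{lemma}\label{crude}
For every lattice $\Lambda$ there is $s>0$ with $\sup_{g\in H}\int_K\alpha(gk)^sdk<\infty$. Moreover, $\int_K\alpha(gk)\,dk\ll_\e e^{\e|g|}$ for every $\e>0$.
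\end{lemma}

\begin{proof}
The first claim follows from Lemmas \ref{sup}(2) and \ref{KM}, since $\alpha\le\max(1,\lambda_1^{-N})$.

For the second we use the system of inequalities of \cite{EMM98}. Let $|b|\le r$. If $\gamma_i(h)>\cond(b)$, apply \eqref{stable} and Proposition \ref{local}(1). Otherwise apply \eqref{gm}. In either case,
$$\int_K\alpha_i(bkh)\,dk\le C_\e e^{\e r}\alpha_i(h)+C(r)\sqrt{\alpha_{i-1}(h)\alpha_{i+1}(h)} .$$
Let $\tilde\alpha=\sum_{i=0}^N\eta^{i(N-i)}\alpha_i$. Since $\eta^{i(N-i)}\sqrt{\alpha_{i-1}\alpha_{i+1}}\le\eta\tilde\alpha$, a small $\eta=\eta(r)$ gives
$$\int_K\tilde\alpha(bkh)\,dk\le C'_\e e^{\e r}\tilde\alpha(h),$$
with $C'_\e$ independent of $r$. Iteration by Lemma \ref{split} yields $\int_K\alpha(gk)dk\ll_r(CC'_\e e^{\e r})^{|g|/r}$. Now take $r$ large.
\end{proof}

\subsection{Induction on pairs of heights}
Fix $\theta>0$. Let $\cL^s$ be the class of functions $\phi\ge0$ on $H$ such that $\int_K\phi(ak)^sdk$ is bounded over the $\theta$-balanced $a\in A^+$.

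\begin{proposition}\label{pairs}
Let $\Lambda$ be Diophantine, let $0<s\le1$, and suppose that $\alpha\in\cL^t$ for all $0<t<s$. If $s<1$, let $\cG$ be the family of all rational subspaces. If $s=1$, let $\cG$ be the family of those not contained in a rational critical subspace. Then, for $0\le i\le j\le N$, the function
$$\phi_{ij}(h)=\sqrt{\alpha_i(h)\alpha_j(h)}\ \mathbf 1_{\{W_j(h)\in\cG\}}$$
belongs to $\cL^\sigma$ for some $\sigma>s$.
\end{proposition}

\begin{proof}
We use downward induction on $j-i$. If $i=0$ or $j=N$, then $\phi_{ij}\ll\alpha^{1/2}$, and the claim is clear. So let $1\le i\le j\le N-1$.

Where $W_j(h)$ is $H$-invariant, we have $\alpha_j\ll1$ and again $\phi_{ij}\ll\alpha^{1/2}$. Let $\phi$ be $\phi_{ij}$, redefined to be zero at these points. Let $\delta(h)$ be the value of $\delta_s$ on the unit Pl\"ucker vector of $hW_j(h)$. On the support of $\phi$ we have $\delta>0$. Since $\alpha_j\gg1$, Proposition \ref{avoid} shows that
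\begin{equation}\label{deltamom}
\delta^{-1}\mathbf 1_{\{\phi>0\}}\in\cL^c\quad\text{for some }c>0.
\end{equation}

\smallskip\noindent\emph{Step 1: small gaps.}
Put $\gamma=\min(\gamma_i,\gamma_j)$. The family $\cG$ is closed under enlarging a subspace, so \eqref{gm} gives
$$\phi^2\le\gamma^{1/2}\,(\phi_{i-1,j}+\phi_{i,j+1})\,\alpha .$$
By induction, the sum in parentheses lies in $\cL^{s_1}$ for some $s_1>s$. Also $\alpha\in\cL^t$ with $t$ as close to $s$ as we wish. H\"older's inequality therefore gives $s'>s$ such that
\begin{equation}\label{birth}
\phi\,\mathbf 1_{\{\gamma\le G\}}\in\cL^{s'}\quad\text{for every }G.
\end{equation}

\smallskip\noindent\emph{Step 2: the last time the gap is small.}
Enlarge the set $\cC$ of Lemma \ref{split} so that it contains all $q$ with $|q|\le1$. Fix $G\ge\gamma(e)$ with $\sqrt G>\cond(q)$ for all $q\in\cC$.

Let $a\in A^+$ be $\theta$-balanced. We may assume that $|a|\ge1$, and write $a=b^n$ with $b\in A^+$ and $\frac12\le|b|\le1$. For $k\in K$, let $l(k)$ be the largest $l\in\{0,\dots,n\}$ with $\gamma(b^lk)\le G$. The set where $l(k)=n$ is handled by \eqref{birth}.

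Suppose that $l(k)=l<n$. By \eqref{stable}, we have $\gamma(b^lk)>\sqrt G$, and the pair $(W_i,W_j)$ is the same at $b^lk,\dots,b^nk$. Let $P=(W,W')$ range over pairs of rational subspaces of dimensions $i$ and $j$, with $W'\in\cG$ not invariant. Put
$$f_P(h)=\bigl(\|h\mathsf w_W\|\,\|h\mathsf w_{W'}\|\bigr)^{-\sigma/2},\qquad\sigma=s+\e .$$
Let $\chi_P(h)$ indicate that $(W_i(h),W_j(h))=P$ and $\sqrt G<\gamma(h)\le G$. Let $\tilde\chi_P(h)$ indicate that $(W_i(h),W_j(h))=P$ and $\gamma(h)\le G^2$. By \eqref{stable}, $\chi_P(h)\le\tilde\chi_P(qh)$ for $q\in\cC$. With $m=n-l$, Lemma \ref{split} gives
\begin{equation}\label{lastexit}
\begin{aligned}
\int_{\{l(k)=l\}}\phi(ak)^\sigma dk&\ll\sum_P\int_K\chi_P(b^lk)f_P(b^nk)\,dk\\
&\ll\sum_P\int_K\tilde\chi_P(b^lk)\int_Kf_P(b^mk'b^lk)\,dk'\,dk .
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Step 3: contraction after that time.}
Let $\tilde\chi_P(h)=1$, and let $w,w'$ be unit Pl\"ucker vectors of $hW$ and $hW'$. We have $\|b^mk'w\|\ge e^{-C_0m}$, and likewise for $w'$. By Cauchy--Schwarz,
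$$\int_Kf_P(b^mk'h)\,dk'\le f_P(h)\,e^{C_0\e m}\Bigl(\int_K\|b^mk'w\|^{-s}dk'\int_K\|b^mk'w'\|^{-s}dk'\Bigr)^{1/2}.$$
By Proposition \ref{local}, both integrals are $\ll_\e e^{\e m}$. The second is also $\ll(\delta(h)e^{\kappa m/2})^{-s}$. Taking a weighted geometric mean of its two bounds, we get, for any $0<\vartheta\le s/2$,
$$\int_Kf_P(b^mk'h)\,dk'\ll_\e\phi(h)^\sigma\,\delta(h)^{-\vartheta}\,e^{((C_0+1)\e-\vartheta\kappa/2)m}.$$

Fix $s''\in(s,s')$, and choose $\vartheta$ with $s''/s'+\vartheta/c\le1$. Then choose $\e\le s''-s$ with $(C_0+1)\e\le\vartheta\kappa/4$. For each $h$, at most one $\tilde\chi_P(h)$ is nonzero. So \eqref{lastexit} is
$$\ll e^{-\vartheta\kappa m/4}\int_K\bigl(\phi^\sigma\delta^{-\vartheta}\mathbf 1_{\{\gamma\le G^2,\ \phi>0\}}\bigr)(b^lk)\,dk\ll e^{-\vartheta\kappa m/4},$$
by \eqref{deltamom}, \eqref{birth} and H\"older's inequality. Summing over $m\ge1$ gives $\phi\in\cL^\sigma$.
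\end{proof}

\begin{proof}[Proof of Theorem \ref{moment}]
Let $s$ be the supremum of the $t\le1$ with $\alpha\in\cL^t$. It is positive by Lemma \ref{crude}. If $s<1$, Proposition \ref{pairs} with $i=j$ gives $\alpha\in\cL^\sigma$ for some $\sigma>s$, a contradiction. Hence $s=1$, and the proposition applies with $s=1$.

Suppose that some $v\in\Lambda^\circ$ has $\|hv\|\le R$. Let $j$ be the number of indices with $\lambda_j(h)\le R$. Then $v\in W_j(h)$, so $W_j(h)\in\cG$. The ball of radius $R$ contains $\ll R^j\alpha_j(h)=R^j\phi_{jj}(h)$ points of $h\Lambda$. The theorem follows from the Cartan decomposition $H=KA^+K$.
\end{proof}

\begin{remark}\label{sharp}
Drop \eqref{W}, let $0\ne Y\in\fa^+$, and suppose that $W=V^{Y>0}$ is rational. The elements $k$ for which $e^{-tY}ke^{tY}$ stays in a fixed neighborhood of $e$ have measure $\gg e^{-t\rho_\fh(Y)}$. For each of them, $e^{-tY}k(\Lambda\cap W)$ has $\gg e^{t\rho_V(Y)}$ points in $B$. So the second bound of Lemma \ref{crude} holds for all lattices if and only if \eqref{W} holds. If equality holds at $Y$, then $W$ alone makes every moment of order greater than one unbounded.
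\end{remark}

\section{An efficient covering of \texorpdfstring{$H_TB$}{the swept region}}\label{s:cover}

In this section we choose, for each $v\in H_TB$, an element of $H$ that carries $v$ into a fixed ball. The point is to use as few elements as the volume allows. We take $B$ to be the unit ball, and put $\cU=\{h\in H:\|h\|\le2,\ \|h^{-1}\|\le2\}$.

\begin{proposition}\label{cover}
There are $C,c>0$, a semialgebraic map $(v,T)\mapsto x(v,T)\in H$ defined for $T\ge1$ and $v\in H_TB$, and bi-$K$-invariant Borel sets $\cS_T\subset H$, such that
\begin{enumerate}
\item $\|x(v,T)v\|\le C$, $\ \cU x(v,T)\subset\cS_T$, and $\cS_T^{-1}\subset H_{CT}$;
\item $\cS_T$ has Haar measure $\ll\vol(H_TB)$;
\item for each $j$, the set of $g\in\cS_T$ with $\|(g^{(j)})^{-1}\|\le T^{1/2}$ has Haar measure $\ll T^{-c}\vol(H_TB)$.
\end{enumerate}
\end{proposition}

\subsection{A minimization problem with a sharp minimum}

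\begin{lemma}\label{slope}
Let $f:[1,\infty)\to(0,\infty)$ be semialgebraic, with $u(s)=\log f(e^s)$ convex and nonincreasing. There are $R_0,C\ge1$, depending only on the complexity of the graph of $f$, such that $f(R)\ge f(R_0)R^{-C}$ for all $R\ge1$.
\end{lemma}

\begin{proof}
The graph of $f$ lies in the zero set of a nonzero polynomial of bounded degree $d$. At a zero, the two largest terms differ by a factor of at most $(d+1)^2$. So the graph of $u$ is covered by $O_d(1)$ strips
$$|ps+qu+\mathrm{const}|\le2\log(d+1),$$
where $(p,q)\ne(0,0)$ are integers of size at most $d$.

Suppose that $u'\le-2d$ on $(0,s_0)$. Then each $ps+qu(s)$ is monotone there, with slope at least $1$ in absolute value. Each strip therefore covers an interval of length $O_d(1)$, and $s_0=O_d(1)$. By convexity, $u'\ge-2d$ beyond a point $\log R_0$ that depends only on $d$. The lemma follows.
\end{proof}

For $v\in V$ and $T\ge1$, define on $S$
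$$\Phi_0(x)=\max\bigl(1,\|xv\|,\langle x^{-1}\rangle/T\bigr),\qquad F_j(x)=\|{\wedge^jx}\|,$$
$$\Psi_{v,T}=\log\Phi_0+\sum_{j=1}^{N-1}\e^j\log F_j .$$
The functions $\Phi_0$ and $F_j$ are semialgebraic on $H$ and have convex logarithms. Each $F_j$ is proper. So $\Psi_{v,T}$ is convex and attains its minimum.

\begin{lemma}\label{sharpmin}
There are a rational $\e>0$ and a constant $C_1$ with the following property. For all $T\ge1$ and $v\in H_TB$, the set $\{\Psi_{v,T}\le\min\Psi_{v,T}+1\}$ has diameter at most $C_1$, and $\Phi_0\le C_1$ on it.
\end{lemma}

\begin{proof}
All constants here are independent of $v$ and $T$. The set $\{\Phi_0\le1\}$ is nonempty. Suppose that $\Phi_{j-1}$ has been defined, has convex logarithm, and takes a value at most $1$. Apply Lemma \ref{slope} to
$$f_j(R)=\min\{F_j(x):\Phi_{j-1}(x)\le R\},$$
and let $R_j$ be the resulting constant $R_0$. Put
$$m_j=f_j(R_j),\qquad\Phi_j=\max(\Phi_{j-1}/R_j,\ F_j/m_j).$$
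Then $\Phi_j$ again has convex logarithm and takes a value at most $1$.

Set $n_0=\log\Phi_0\ge0$ and $n_j=\log(F_j/m_j)$, and write $n_j^\pm$ for the positive and negative parts. Lemma \ref{slope} gives $F_j\ge m_j\max(1,\Phi_{j-1})^{-C}$. Hence $n_j^-\le C\sum_{i<j}n_i^+$. For small $\e$ this yields $\sum\e^jn_j^-\le\frac13\sum\e^jn_j^+$, so that
$$\sum_{j=0}^{N-1}\e^jn_j\ge\frac12\sum_{j=0}^{N-1}\e^j|n_j| .$$
The left side differs from $\Psi_{v,T}$ by a quantity independent of $x$. It is $O(1)$ at a point where $\Phi_{N-1}\le1$. So on the set in the statement, $\Phi_0\ll1$ and $F_j\asymp m_j$ for all $j$.

That set is convex. If its diameter were unbounded, we would find segments $\{Ke^{sY}x:|s|\le r\}$ in such sets, with $|Y|=1$ and $r\to\infty$. Let $e_1,\dots,e_N$ be left singular vectors of $x$, in decreasing order of singular value. Then, for $|s|\le r$,
$$\|e^{sY}(e_1\wedge\dots\wedge e_j)\|\le F_j(e^{sY}x)/F_j(x)\ll1 .$$
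Passing to a limit, we get $Y$ with $|Y|=1$ and a basis for which this bound holds for all $s\in\R$. Since $Y$ is symmetric, it kills every $e_1\wedge\dots\wedge e_j$. Thus $Y$ is both strictly triangular and symmetric, which is impossible.
\end{proof}

\subsection{Regions that are thin in one factor}
Let $B_T^{(j)}$ be the union of the sets $hB$ with $h\in H_T$ and $\|h^{(j)}\|\le T^{1/2}$.

\begin{lemma}\label{thin}
There is $c>0$ with $\vol(B_T^{(j)})\ll T^{-c}\vol(H_TB)$. In particular, $\vol(H_TB)\to\infty$.
\end{lemma}

\begin{proof}
Let $\pi$ be the projection onto an irreducible submodule of $V$ on which $H^{(j)}$ acts nontrivially. Put $u(v)=\|\pi v\|^{-s}$ with $s$ small. Choose $h\in H^{(j)}$ with $\|h\|=T^{1/2}$. By Lemma \ref{sup},
$$\int_Ku(h^{\pm1}kv)\,dk\ll T^{-c/2}u(v).$$
The sets $E=B_T^{(j)}$ and $E'=H_TB$ are $K$-invariant, and $hE\subset E'$. By Cauchy--Schwarz and averaging over $K$,
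$$\vol(E)^2\le\int_E\frac{u(hv)}{u(v)}\,dv\int_{E'}\frac{u(h^{-1}v)}{u(v)}\,dv\ll T^{-c}\vol(E)\vol(E').$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
The function $\exp\Psi_{v,T}(x)$ is semialgebraic in $(v,T,x)$. So we can choose a minimizer $x(v,T)$ semialgebraically. Let $\mathcal X_T\subset H$ be the set of all minimizers for all $v\in H_TB$, and put $\cS_T=\cU\mathcal X_T$. These sets are semialgebraic and bi-$K$-invariant. Lemma \ref{sharpmin} gives (1).

Let $x$ be a minimizer for $v\in H_TB$, and let $v'$ lie in the ellipsoid $v+\eta x^{-1}B$. If the constant $\eta$ is small, then $|\Psi_{v',T}-\Psi_{v,T}|\le\frac12$ within distance $C_1+1$ of $x$. By Lemma \ref{sharpmin}, $\Psi_{v',T}$ is then larger on the sphere of this radius than at $x$. By convexity, every minimizer for $v'$ lies inside the sphere.

Choose a maximal $(2C_1+3)$-separated subset of $K\backslash\mathcal X_T$, and one such ellipsoid for each of its points. By the previous paragraph these ellipsoids are disjoint. They have equal volume, and they lie in a fixed dilate of $H_TB$, because $H_{CT}\subset H_TH_C$. So the subset has $\ll\vol(H_TB)$ points. Every point of $K\backslash\cS_T$ is within a bounded distance of one of them, which gives (2).

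For (3), run the same argument with the minimizers that satisfy $\|(x^{(j)})^{-1}\|\ll T^{1/2}$. The ellipsoids now lie in a fixed dilate of $B_T^{(j)}$, and Lemma \ref{thin} applies.
\end{proof}

\section{Equidistribution and counting}\label{s:count}

We now combine the moment bound with the covering. By Ratner's theorem \cite{Ratner}, $\overline{H\Lambda}=L\Lambda$ for a closed connected group $L\supset H$. This orbit carries an $L$-invariant probability measure $\mathsf m$, which is $H$-ergodic.

We assume that Siegel's formula holds on an $L$-invariant open set $V'\subset V\smallsetminus\{0\}$:
\begin{equation}\label{siegel}
\int_{L\Lambda}\sum_{v\in\Delta\cap V'}f(v)\,d\mathsf m(\Delta)=\frac1{\covol(\Lambda)}\int_Vf(v)\,dv\qquad(f\in C_c(V)).
\end{equation}

\begin{theorem}\label{general}
Assume \eqref{W} and \eqref{siegel}, and let $\Lambda$ be Diophantine. Let $R_T\subset H_TB$ be sets of bounded complexity with $\Lambda\cap R_T\subset\Lambda^\circ\cap V'$. Then \eqref{asymp} holds.
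\end{theorem}

When $L=\SL(V)$, formula \eqref{siegel} holds with $V'=V\smallsetminus\{0\}$ \cite{Siegel}. The origin is negligible by Lemma \ref{thin}. So Theorem \ref{general} and Lemma \ref{liou} imply Theorem \ref{main}.

\subsection{Equidistribution over semialgebraic sets}
Let $g_n\in H$ tend to infinity in every simple factor. Shah's theorem \cite[Corollary 1.2]{Shah} states that
\begin{equation}\label{shah}
\int_KF(k,g_nk\Lambda)\,dk\to\int_K\int_{L\Lambda}F\,d\mathsf m\,dk\qquad(F\in C_c(K\times L\Lambda))
\end{equation}
when $F$ does not depend on $k$.

The general case follows in the usual way. We may assume that $g_n\in A^+$. Let $X$ be a vector in the highest root space of a simple factor. Suitable elements $k_n=\exp(t_n(X-X^\intercal))$ satisfy $k_n\to e$ and $g_nk_ng_n^{-1}\to\exp X$. So every limit measure on $K\times L\Lambda$ is invariant under all these $\exp X$, acting on the second coordinate. They generate a group that is ergodic for $\mathsf m$, by the Mautner phenomenon. Hence the limit is the product measure.

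\begin{proposition}\label{equi}
Assume the hypotheses of Theorem \ref{general} on $\Lambda$. Let $g_n\to\infty$ be $\theta$-balanced, let $B'\subset V$ be a ball, and let $\cE_n\subset K\times B'$ be sets of bounded complexity. Suppose that $v\in\Lambda^\circ\cap V'$ whenever $v\in\Lambda$ and $(k,g_nkv)\in\cE_n$. Put $\lambda=dk\otimes\vol/\covol(\Lambda)$. Then
$$\int_K\#\{v\in\Lambda:(k,g_nkv)\in\cE_n\}\,dk-\lambda(\cE_n)\to0 .$$
\end{proposition}

\begin{proof}
Let $\chi\in C_c(L\Lambda)$ with $0\le\chi\le1$. Define measures on $K\times V$ by
$$\nu_n(f)=\int_K\chi(g_nk\Lambda)\sum_{v\in\Lambda\cap V'}f(k,g_nkv)\,dk .$$
Since $V'$ is $L$-invariant, the integrand is a continuous function of $(k,g_nk\Lambda)$. By \eqref{shah} and \eqref{siegel}, $\nu_n$ converges vaguely to a measure $\nu\le\lambda$. Moreover, $(\lambda-\nu)(K\times B')\to0$ as $\chi\uparrow1$.

By Theorem \ref{moment} and H\"older's inequality, the integral in the statement differs from $\nu_n(\cE_n)$ by
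$$\ll\Bigl(\int_K\bigl(1-\chi(g_nk\Lambda)\bigr)dk\Bigr)^{c/(1+c)}.$$
By \eqref{shah}, the limit of this bound also tends to $0$ as $\chi\uparrow1$. It remains to show that $\nu_n(\cE_n)-\nu(\cE_n)\to0$ for fixed $\chi$.

Any subsequence has a further subsequence along which $\cE_n$ is given by a fixed Boolean formula in polynomials $P_{n,i}$. We may discard those that vanish on $K\times V$. After normalizing the others as functions on $K\times V$, we may assume that they converge to nonzero functions $P_i$. The zero sets of the $P_i$ are $\lambda$-null.

Let $\cE\subset K\times B'$ be given by the same formula in the $P_i$. For each $\eta>0$ and large $n$, the sets $\cE_n$ and $\cE$ agree outside $\{\min_i|P_i|\le\eta\}$. The portmanteau theorem shows that $\nu_n(\cE_n)$ and $\nu(\cE_n)$ both tend to $\nu(\cE)$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}
After scaling, $B$ is the unit ball. Normalize Haar measure on $H$ so that $\cU$ has measure one. With the notation of Proposition \ref{cover}, put
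$$E_{h,T}=\{hv:\ v\in R_T,\ h\in\cU x(v,T)\}.$$
These sets lie in a fixed ball $B'$, and they are empty unless $h\in\cS_T$. For each $v\in V$,
$$\mathbf 1_{R_T}(v)=\int_{\cS_T}\mathbf 1_{E_{h,T}}(hv)\,dh .$$
Sum this over $\Lambda$, integrate it over $V$, and use the right $K$-invariance of $\cS_T$. We obtain
$$\#(\Lambda\cap R_T)-\frac{\vol(R_T)}{\covol(\Lambda)}=\int_{\cS_T}\mathsf e(g,T)\,dg,$$
where
$$\mathsf e(g,T)=\int_K\Bigl(\#(gk\Lambda\cap E_{gk,T})-\frac{\vol(E_{gk,T})}{\covol(\Lambda)}\Bigr)dk .$$

First consider the $g\in\cS_T$ with $\|(g^{(j)})^{-1}\|>T^{1/2}$ for all $j$. They satisfy $|g^{(j)}|\asymp\log T$, so they are $\theta$-balanced for a fixed $\theta$. The sets $\{(k,y):y\in E_{gk,T}\}$ have bounded complexity, by the Tarski--Seidenberg principle. Proposition \ref{equi}, applied to arbitrary sequences, shows that $\mathsf e(g,T)\to0$ uniformly in these $g$. By Proposition \ref{cover}(2), they contribute $o(\vol(H_TB))$.

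For the other $g\in\cS_T$, Lemma \ref{crude} gives $|\mathsf e(g,T)|\ll\int_K\alpha(gk)\,dk\ll_\e T^\e$. By Proposition \ref{cover}(3), they contribute $\ll T^{\e-c}\vol(H_TB)$. Take $\e<c$. \qed

\section{Applications}\label{s:ex}

In each application we check \eqref{W}, identify the critical subspaces, and compare $R_T$ with $H_TB$.

\subsection{Gram matrices: proof of Theorem \ref{gram}}
Let $H=\SO(Q)^\circ$ act on $V=(\R^m)^\ell$, and let $\Lambda=(\Z^m)^\ell$. The group $H$ is simple. Choose coordinates $(x,y)\in\R^p\times\R^q$ with $Q=|x|^2-|y|^2$, and use them to define the Euclidean structure.

If $Y\in\fp$ has eigenvalues $\pm t_1,\dots,\pm t_q,0,\dots,0$ on $\R^m$, with $t_1\ge\dots\ge t_q\ge0$, then
$$\rho_V(Y)=\ell\sum_it_i,\qquad\rho_\fh(Y)=\sum_i(m-2i)t_i .$$
When $j$ of the $t_i$ equal $1$ and the rest vanish, these are $j\ell$ and $j(m-j-1)$. So \eqref{W} is strict for $\ell\le p-2$. For $\ell=p-1$ it holds, with equality only when $t_1=\dots=t_q$.

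The invariant subspaces are $\R^m\otimes Z$ with $Z\subset\R^\ell$. This family is defined over $\Q$, whatever $Q$ is. By Lemma \ref{liou}, $\Lambda$ is Diophantine in both cases of the theorem.

Tuples in a proper invariant subspace are linearly dependent. When $\ell=p-1$, every other critical subspace lies in $(I^\perp)^\ell$ for a maximal isotropic subspace $I$, with $\perp$ taken for $Q$. There the Gram matrix has rank at most $p-q<\ell$. So $R_T$ meets no critical subspace.

The group $H$ is a maximal connected subgroup of $\SL_m(\R)$, and $Q$ is irrational. Ratner's theorem and the Borel density theorem therefore give $L=\SL_m(\R)$. Since $\ell<m$, formula \eqref{siegel} holds with $V'$ the set of linearly independent tuples \cite{Siegel,Rogers}.

\smallskip\noindent\emph{Containment.}
Let $v=((x_i,y_i))_{i\le\ell}\in R_T$. The action of $\mathrm O(\ell)$ commutes with $H$, so we may assume that the $y_i$ are orthogonal, with lengths $s_1\ge\dots\ge s_\ell$. Then $\langle x_i,x_j\rangle=s_i^2\delta_{ij}+O(1)$.

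Let $s_1,\dots,s_l$ be the lengths exceeding a large constant, and put $f_j=y_j/s_j$ for $j\le l$. Gram--Schmidt applied to $x_1,\dots,x_l$ gives orthonormal vectors $e_j$. By induction on $j$,
$$\langle x_i,e_j\rangle=s_j\delta_{ij}+O(1/s_j)\qquad(i\le\ell,\ j\le l).$$
Let $h\in H$ multiply $e_j\pm f_j$ by $s_j^{\mp1}$ and fix the orthogonal complement. Then $\|hv\|\ll1$ and $\|h^{-1}\|\ll T$. Thus $R_T\subset H_TB$ for a large ball $B$.

\smallskip\noindent\emph{Volume.}
Regard $x$ and $y$ as matrices with $\ell$ columns. By Wishart's formula, the set where $\|y\|<T$ and $x^\intercal x-y^\intercal y\in\Omega$ has volume
$$c\int_\Omega\int_{\|y\|<T}\det(\Sigma+y^\intercal y)^{(p-\ell-1)/2}\,\mathbf 1_{\{\Sigma+y^\intercal y>0\}}\,dy\,d\Sigma .$$
The determinant is $O(T^{2r})$, so the volume is $\ll T^{q\ell+r(p-\ell-1)}=T^{r(m-r-1)}$. This bound holds for any bounded $\Omega$, and hence for $\vol(H_TB)$.

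Conversely, take $\Sigma_0\in\Omega$ and a small $y_0$ of rank $r$ such that $\Sigma_0$ is positive definite on $\ker y_0$. For $(\Sigma,y/T)$ near $(\Sigma_0,y_0)$ and large $T$, the matrix $\Sigma+y^\intercal y$ is positive definite with determinant $\gg T^{2r}$. So $\vol(R_T)\gg T^{r(m-r-1)}$, and Theorem \ref{general} completes the proof. \qed

\subsection{Symmetric determinants: proof of Theorem \ref{sym}}
Let $H$ be the image of $\SL_n(\R)$ acting on $V=\Sym_n(\R)$ by $v\mapsto hvh^\intercal$. The edge $Y_j$ has $j$ diagonal entries $n-j$ and $n-j$ entries $-j$. Its eigenvalues on $V$ are $2(n-j)$, $n-2j$ and $-2j$. Counting multiplicities gives
$$\rho_V(Y_j)=j(n-j)\bigl(1+\max(j,n-j)\bigr),\qquad\rho_\fh(Y_j)=nj(n-j).$$
So \eqref{W} holds, with equality on the edges only for $j=1$ and $j=n-1$.

Since $n\ge3$, these two elements have no zero eigenvalue. By Lemma \ref{cone}, the critical subspaces are the $K$-translates of $V^{Y_1>0}$ and $V^{Y_{n-1}>0}$. They consist of matrices of rank at most $2$ and $n-1$ respectively, so $\det$ vanishes on them.

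By Pieri's rule, $\mathfrak{sl}(V)/\fh$ is irreducible. Hence $L=H$ or $L=\SL(V)$. Suppose that $L=H$. By the Borel density theorem, the line $\R\det$ of invariant forms of degree $n$ is then rational in a basis of $\Lambda$. This is excluded by hypothesis, so $H\Lambda$ is dense.

Let $v=k\diag(x_i)k^\intercal$ with $|x_i|\le T$ and $|\det v|\le1$. Choose positive numbers $z_i$ with $|x_i|\le z_i\le T$ and $\prod z_i=1$. Then $k\diag(\sqrt{z_i})$ lies in $H_T$ and carries a bounded matrix to $v$. After scaling, the region $R_T$ of the theorem lies in $H_TB$ for a large ball $B$. Conversely, $\|v\|\ll T$ and $|\det v|\ll1$ on $H_TB$.

Lebesgue measure is proportional to $\prod_{i<j}|x_i-x_j|\,dx\,dk$, and we may take $|x_n|$ to be the smallest of the $|x_i|$. Substitute $x_i=Ty_i$ for $i<n$, and $\zeta=\det v$. The measure becomes
$$T^{n(n-1)/2}\prod_{i<j<n}|y_i-y_j|\ \prod_{i<n}\Bigl|1-\frac{x_n}{x_i}\Bigr|\ dy\,d\zeta\,dk .$$
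The second product is at most $2^{n-1}$ and tends to $1$ almost everywhere. Dominated convergence gives $\vol(R_T)\sim C(b-a)T^{n(n-1)/2}$ and $\vol(H_TB)\ll T^{n(n-1)/2}$.

Theorem \ref{main} now gives the result for polyhedral norms. The general case follows by approximating the norm from both sides. \qed

\begin{remark}
Let $\SL_n(\R)\times\SL_n(\R)$ act on $\M_n(\R)$. On each edge $Y_j$, both sides of \eqref{W} equal $nj(n-j)$. The critical subspaces are the column- and row-isotropic subspaces of \cite{KO}. The argument above, with singular values in place of eigenvalues and $H_{\sqrt T}$ in place of $H_T$, recovers \cite[Theorem 1.1]{KO}.
\end{remark}

\subsection{Characteristic polynomials: proof of Theorem \ref{eig}}\label{s:eig}
Let $H$ be the image of $G=\SL_n(\R)$ acting on $V=\M_n(\R)$ by conjugation. Then $\rho_V=\rho_\fh$, and $H_T$ is the image of $G_T=\{h:\cond(h)\le T\}$.

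Under $\tr(vw)$, the space $V^{Y>0}$ is orthogonal to $V^{Y\ge0}$. So this form is degenerate on every critical subspace that is not invariant. A proper nonzero invariant subspace cannot be rational, since $H\Lambda$ is dense. Hence there is no rational critical subspace.

Normal matrices with bounded eigenvalues are bounded, so $R_T\subset H_TB$ for a large ball $B$. Covering $G_T$ by left translates of a fixed neighborhood of $e$ gives $\vol(H_TB)\ll\vol(G_{2T})$. In Cartan coordinates,
$$\vol(G_T)\asymp\int_{t_j\ge0,\ \sum t_j\le\log T}e^{\sum_j j(n-j)t_j}\,dt_1\cdots dt_{n-1},$$
which has the order stated in the theorem. It remains to show that $\vol(R_T)\gg\vol(G_T)$.

Choose a normal block-diagonal matrix, with blocks of size at most two, whose characteristic polynomial is separable and lies in $\Omega$. Let $Z$ be its centralizer in $G$. By Weyl's integration formula,
$$\vol(R_{2T})\gg\vol_{G/Z}(G_TZ/Z)=\int_{G_T}\vol_Z\{z\in Z:hz\in G_T\}^{-1}\,dh .$$
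Consider the $h=k_1ak_2\in G_T$ with $\cond(h)\ge\eta T$ and with all entries of $k_2$ at least $\eta$ in absolute value. For small $\eta$, they form a positive proportion of $G_T$. The blocks of each $z\in Z$ are conformal, so
$$\|hz\|\ge\|h\|\,\|e_1^\intercal k_2z\|\gg\|h\|\,\|z\|.$$
The same bound holds for the inverses. Thus $hz\in G_T$ confines $z$ to a fixed compact set. This gives the lower bound, and Theorem \ref{main} completes the proof. \qed

\begin{remark}
Write $\Lambda=g\Z^N$, where $N=n^2$. There is $d=d(n)$ such that density and nondegeneracy both hold whenever the entries of $g$ satisfy no nontrivial rational polynomial relation of degree at most $d$. For example, the entries may be $2^{1/p_i}$ for distinct primes $p_i>d$.

Indeed, for a subspace $W_0$ defined over $\Q$, the discriminant of the trace form on $gW_0$ is a nonzero rational polynomial in $g$ of bounded degree. If $H\Lambda$ is not dense, then $\mathfrak l=g^{-1}\operatorname{Lie}(L)g$ is a proper subalgebra of $\mathfrak{sl}_N$ defined over $\Q$ \cite{Shah91}. The inclusion $g^{-1}\fh g\subset\mathfrak l$ is a system of rational polynomial equations of bounded degree in $g$. It does not hold identically, because $\mathfrak{sl}_N$ is simple.
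\end{remark}

\begin{thebibliography}{99}

\bibitem{Bacak} M.~Ba\v c\'ak. \emph{Convex Analysis and Optimization in Hadamard Spaces}. De Gruyter, 2014.

\bibitem{BK} Y.~Benoist and T.~Kobayashi. Tempered reductive homogeneous spaces. \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem{BQ} Y.~Benoist and J.-F.~Quint. Random walks on finite volume homogeneous spaces. \emph{Invent. Math.} 187 (2012).

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{BP} A.~Borel and G.~Prasad. Values of isotropic quadratic forms at $S$-integral points. \emph{Compositio Math.} 83 (1992).

\bibitem{CKM} R.~Chiriv\`\i, S.~Kumar, and A.~Maffei. Components of $V(\rho)\otimes V(\rho)$. \emph{Transform. Groups} 22 (2017).

\bibitem{DM89} S.~G.~Dani and G.~A.~Margulis. Values of quadratic forms at primitive integral points. \emph{Invent. Math.} 98 (1989).

\bibitem{DM93} S.~G.~Dani and G.~A.~Margulis. Limit distributions of orbits of unipotent flows and values of quadratic forms. \emph{Adv. Soviet Math.} 16 (1993).

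\bibitem{EMM98} A.~Eskin, G.~Margulis, and S.~Mozes. Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. \emph{Ann. of Math.} 147 (1998).

\bibitem{EMM05} A.~Eskin, G.~Margulis, and S.~Mozes. Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori. \emph{Ann. of Math.} 161 (2005).

\bibitem{EMS} A.~Eskin, S.~Mozes, and N.~Shah. Unipotent flows and counting lattice points on homogeneous varieties. \emph{Ann. of Math.} 143 (1996).

\bibitem{GW} A.~Gorodnik and B.~Weiss. Distribution of lattice orbits on homogeneous varieties. \emph{Geom. Funct. Anal.} 17 (2007).

\bibitem{Han} J.~Han. Distribution of values at tuples of integer vectors under symplectic forms. arXiv:2511.01184.

\bibitem{HLM} J.~Han, S.~Lim, and K.~Mallahi-Karai. Asymptotic distribution for pairs of linear and quadratic forms at integral vectors. arXiv:2111.06139.

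\bibitem{Igusa} J.~Igusa. On certain representations of semi-simple algebraic groups and the arithmetic of the corresponding invariants. \emph{Invent. Math.} 12 (1971).

\bibitem{Jost} J.~Jost. Convex functionals and generalized harmonic maps into spaces of non positive curvature. \emph{Comment. Math. Helv.} 70 (1995).

\bibitem{Kim} W.~Kim. Moments of Margulis functions and indefinite ternary quadratic forms. arXiv:2403.16563.

\bibitem{KO} W.~Kim and H.~Oh. Determinant values on lattices. arXiv:2607.18038.

\bibitem{Kl} D.~Kleinbock. An extension of quantitative nondivergence and applications to Diophantine exponents. \emph{Trans. Amer. Math. Soc.} 360 (2008).

\bibitem{KM} D.~Kleinbock and G.~Margulis. Flows on homogeneous spaces and Diophantine approximation on manifolds. \emph{Ann. of Math.} 148 (1998).

\bibitem{Lin} Z.~Lin. Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups. arXiv:2511.15696.

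\bibitem{Ratner} M.~Ratner. Raghunathan's topological conjecture and distributions of unipotent flows. \emph{Duke Math. J.} 63 (1991).

\bibitem{Rogers} C.~A.~Rogers. Mean values over the space of lattices. \emph{Acta Math.} 94 (1955).

\bibitem{Shah91} N.~A.~Shah. Uniformly distributed orbits of certain flows on homogeneous spaces. \emph{Math. Ann.} 289 (1991).

\bibitem{Shah} N.~A.~Shah. Limit distributions of expanding translates of certain orbits on homogeneous spaces. \emph{Proc. Indian Acad. Sci. Math. Sci.} 106 (1996).

\bibitem{Siegel} C.~L.~Siegel. A mean value theorem in geometry of numbers. \emph{Ann. of Math.} 46 (1945).

\bibitem{ST} O.~N.~Solan and N.~Tamam. Geometric interpretation of quantitative instability. arXiv:2209.01475.

\bibitem{Weil} A.~Weil. Sur la formule de Siegel dans la th\'eorie des groupes classiques. \emph{Acta Math.} 113 (1965).

\bibitem{Yukie} A.~Yukie. Prehomogeneous vector spaces and ergodic theory I. \emph{Duke Math. J.} 90 (1997).

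\end{thebibliography}
\end{document}
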